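\documentclass[12pt]{article}
\usepackage{a4wide,amsmath,amsthm,amssymb}

\def\RR{{\mathbb R}}
\def\CC{{\mathbb C}}
\def\ZZ{{\mathbb Z}}
\def\EE{{\mathbb E}}
\def\PP{{\mathbb P}}
\def\A{{\mathcal A}}
\def\D{{\mathcal D}}
\def\F{{\mathcal F}}
\def\H{{\mathcal H}}
\def\M{{\mathcal M}}
\def\e{\varepsilon}
\def\t{\theta}
\def\z{\zeta}
\def\<{\langle}
\def\>{\rangle}
\def\one{{\mathbf 1}}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\title{Strict locality of two-dimensional quantum field models with rapidity-dependent scattering}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
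We determine which diagonal factorizing S-matrices without bound states give strictly local Borchers triples. Strict locality, the wedge-split property and modular nuclearity are all equivalent to one matrix inequality for the zeros of the S-matrix. If it fails and the model is indecomposable, small double cones contain no nontrivial observables. This decides strict locality for tensor products twisted by Longo-Witten endomorphisms.

The sinh-Gordon and the $\mathrm{O}(N)$ $\sigma$-model S-matrices give Haag-Kastler nets without any minimal length. Every regular S-matrix satisfies modular nuclearity at large distances.
\end{abstract}

\section{Introduction}

A Haag-Kastler net on two-dimensional Minkowski space can be built in two steps. One constructs the algebra of a wedge, and then shows that the vacuum is cyclic for the intersections of opposite wedge algebras. The second property, strict locality, is the difficult one. Tanimoto \cite{T} proved it for tensor products of wedge-split models twisted by an inner symmetry. The two factors then scatter with a constant phase. He also introduced twists that depend on the rapidity through an inner function $\varphi$, using the endomorphisms of Longo and Witten \cite{LW} (see also \cite{BT}). Their strict locality was expected but left open.

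To our knowledge, strict locality for all double cones has not been established for any of the factorizing S-matrix models with rapidity-dependent scattering. Modular nuclearity holds at all distances for the scattering functions $\pm1$ \cite{BL,L05}. For regular scalar S-matrices with $S(0)=-1$ it was stated in \cite{L08}, but the corrected estimate gives it only beyond a minimal distance \cite{L15,AL}. Alazzawi and Lechner \cite{AL} extended the large-distance result to S-matrices with an ``intertwiner property''. They verified this property for a family of diagonal S-matrices and left it open for the $\mathrm{O}(N)$ $\sigma$-models. The twisted free fields of \cite{T} are bosonic, and these results do not apply to them.

In this paper we solve the problem for all diagonal S-matrices. Let $\pi Z_{ab}$ be the total increase of the phase of the amplitude $S_{ab}$ along the real line. For neutral particles, $Z_{ab}$ counts the zeros of $S_{ab}$ in the physical strip. Let $\e$ be the diagonal matrix with $S_{aa}(0)=(-1)^{\e_a}$, $\e_a\in\{0,1\}$. We prove (Theorem \ref{th:main}) that
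\[
\text{strict locality}\iff\text{wedge-split property}\iff\text{modular nuclearity}\iff Z\le 2\e .
\]
Thus two Ising models twisted by $\varphi$ are strictly local exactly when $\varphi$ has degree at most two. Two free fields twisted by a nonconstant $\varphi$ never are, contrary to the expectation in \cite{T}. The strictly local scalar models are the free field, the Ising model and the sinh-Gordon family. In particular, the minimal distance cannot be removed from the result of \cite{L08} in general.

The positive part goes beyond diagonal scattering. We prove modular nuclearity at large distances for every regular S-matrix (Theorem \ref{th:large}), and at all distances for the $\mathrm{O}(N)$ $\sigma$-models (Theorem \ref{th:on}).

Several ingredients have antecedents. The analyticity of wave functions in Section \ref{common} is known \cite{L08,AL,BC}; we derive it again in the form we need. Kozlowski \cite{K} used potential theory to bound the $n$-particle term of sinh-Gordon two-point functions by $\exp(-cn^2/\log^3n)$, starting from explicit form factors. We obtain this rate for arbitrary elements of the wedge algebra. Trivial relative commutants have been obtained in other models by approximating the vacuum projection \cite{LSc,CL}, and we follow that strategy with different approximants. Finally, the thermodynamic Bethe ansatz predicts a singularity at a finite scale for bosonic S-matrices and for S-matrices with too many zeros \cite{MS,CFLNZ,AhL}. Our dichotomy agrees with this prediction but does not use it.

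The plan is as follows. Section \ref{prelim} recalls the models, and Section \ref{common} contains arguments needed in both directions. We prove modular nuclearity in Section \ref{nuclearity} and the failure of strict locality in Section \ref{failure}. Section \ref{examples} treats concrete models.

\section{Preliminaries}\label{prelim}

\subsection{Borchers triples and modular nuclearity}

Let $W_{\rm R}=\{a\in\RR^2:a_1>|a_0|\}$. A {\bf Borchers triple} $(\M,U,\Omega)$ consists of a von Neumann algebra, a positive energy representation of $\RR^2$ with $U(a)\M U(a)^*\subset\M$ for $a\in W_{\rm R}$, and an invariant vector that is cyclic and separating for $\M$. We write $U(s)=U((0,s))$ and $\M_s=U(s)\M U(s)^*$. A double cone $O$ of {\bf width} $s$ is a Poincar\'e transform of $W_{\rm R}\cap((0,s)-W_{\rm R})$, and $\A(O)$ is the corresponding transform of $\M\cap\M_s'$. The boosts are given by the modular group $\Delta^{it}$ of $(\M,\Omega)$.

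The triple is {\bf strictly local} if $\Omega$ is cyclic for every $\A(O)$. It is {\bf wedge-split} if for every $s>0$ there is a type I factor between $\M_s$ and $\M$. It satisfies {\bf modular nuclearity} if
\[
\Xi(s):\M\to\H,\qquad A\mapsto\Delta^{1/4}U(s)A\Omega
\]
is nuclear for every $s>0$. In our models $\M$ is a factor, and the following is known. Modular nuclearity implies the wedge-split property \cite{BDL,BL}, which implies strict locality \cite[Theorem 2.5]{L08}, \cite[Section 4]{T}. If $\Xi(s)$ is nuclear for all large $s$, then $\Omega$ is cyclic for all sufficiently wide double cones \cite{L08,AL}.

\subsection{Factorizing S-matrix models}

Let $I$ be a finite set of indices with an involution $a\mapsto\bar a$ and masses $m_a=m_{\bar a}\ge m_0>0$. For $x=(\t,a)\in\RR\times I$ we put $\bar x=(\t,\bar a)$ and $x+i\lambda=(\t+i\lambda,a)$. The integral $\int dx$ includes the sum over $a$.

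An {\bf S-matrix} \cite[Definition 2.1]{AL} is a bounded continuous function from the strip $0\le\im\z\le\pi$ to $B(\CC^I\otimes\CC^I)$, holomorphic in the interior. It solves the Yang-Baxter equation, is TCP and translation invariant, and satisfies
\[
S(\t)^*=S(\t)^{-1}=S(-\t),\qquad S^{ab}_{cd}(i\pi-\t)=S^{b\bar d}_{\bar ac}(\t).
\]
It is {\bf regular} if it is also holomorphic and bounded on $|\im\z|<\kappa$ for some $\kappa\in(0,\pi/2)$.

The $n$-particle space $\H_n\subset L^2(\RR^n)\otimes(\CC^I)^{\otimes n}$ consists of the functions with
\begin{equation}\label{exch}
\Psi(\dots,\t_j,\t_{j+1},\dots)=S(\t_{j+1}-\t_j)_{j,j+1}\Psi(\dots,\t_{j+1},\t_j,\dots).
\end{equation}
These relations define a unitary representation of $\mathfrak S_n$, whose average $P$ is the projection onto $\H_n$. Put $\H=\bigoplus\H_n$, with vacuum $\Omega$ and finite particle subspace $\F$. The operator $U(s)$ multiplies by $\exp(-is\sum m_{a_j}\sinh\t_j)$, and the Hamiltonian $H$ by $\sum m_{a_j}\cosh\t_j$. The creation operators are $z^\dagger(\xi)\Psi=\sqrt{n+1}\,P(\xi\otimes\Psi)$. With summation over repeated indices, they and their adjoints satisfy
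\begin{equation}\label{zf}
\begin{aligned}
z_a(\t)z_b(\t')&=S^{ba}_{dc}(\t-\t')z_c(\t')z_d(\t),\\
z^\dagger_a(\t)z^\dagger_b(\t')&=S^{cd}_{ab}(\t-\t')z^\dagger_c(\t')z^\dagger_d(\t),\\
z_a(\t)z^\dagger_b(\t')&=S^{ac}_{bd}(\t'-\t)z^\dagger_c(\t')z_d(\t)+\delta_{ab}\delta(\t-\t').
\end{aligned}
\end{equation}

For $\xi$ in the $\CC^I$-valued Hardy space $H^2$ of the strip $0<\im\z<\pi$, the field of the left wedge is
\[
\phi(\xi)=\phi^+(\xi)+\phi^-(\xi)=\int\xi(x)z^\dagger(x)\,dx+\int\xi(\bar x+i\pi)z(x)\,dx .
\]
It is essentially self-adjoint on $\F$ if $\xi(\bar x+i\pi)=\overline{\xi(x)}$, and $\M$ is defined as the commutant of the resulting unitaries $e^{i\phi(\xi)}$. (The usual test functions supported in the left wedge give a dense set of such $\xi$, hence the same algebra.) We use the following results of \cite{BL,LS,AL}. The triple $(\M,U,\Omega)$ is a Borchers triple, $\M$ is a factor, and the modular objects are
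\[
(J\Psi)(x_1,\dots,x_n)=\overline{\Psi(\bar x_n,\dots,\bar x_1)},\qquad
(\Delta^{\lambda/2\pi}\Psi)(\t)=\Psi(\t-i\lambda\one),
\]
where $\one=(1,\dots,1)$. In particular $\Xi(s)=e^{-sH}\Xi(0)$ and $\|\Xi(0)\|\le1$. Under modular nuclearity the net is asymptotically complete, and its scattering operator is the factorizing one determined by $S$.

We write $\nu_j=-i\partial/\partial\t_j$ for the Fourier variables, so that the shift $\t\mapsto\t-i\lambda$, $\lambda\in\RR^n$, is the operator $e^{\lambda\cdot\nu}$. Let $\lambda^{(l)}=(\pi,\dots,\pi,0,\dots,0)$, with $l$ entries equal to $\pi$. The convex hull of these points is
\[
\Lambda_n=\{\pi\ge\lambda_1\ge\dots\ge\lambda_n\ge0\}.
\]
The letters $C,c$ denote positive constants independent of the particle number. They may change from line to line.

\subsection{Diagonal S-matrices}

An S-matrix is {\bf diagonal} if $S^{ab}_{cd}=S_{ab}\delta_{ad}\delta_{bc}$. The conditions then read
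\[
\overline{S_{ab}(\t)}=S_{ab}(\t)^{-1}=S_{ba}(-\t)=S_{\bar ab}(\t+i\pi).
\]
For $x=(\t,a)$ and $y=(\t',b)$ we put $S(x,y)=S_{ab}(\t'-\t)$. Then \eqref{exch} becomes $\Psi(\dots,x,y,\dots)=S(x,y)\Psi(\dots,y,x,\dots)$.

Each $S_{ab}$ is an inner function of $e^\z$ in the upper half-plane, continuous on the boundary except possibly at $0$ and $\infty$. It is therefore a Blaschke product times
\begin{equation}\label{sing}
E_{ab}(\z)=\exp(i\alpha_{ab}e^\z-i\alpha_{ba}e^{-\z}),\qquad\alpha_{ab}\ge0 .
\end{equation}
Define
\[
K_{ab}=-i\frac{S_{ab}'}{S_{ab}}\ge0,\qquad Z_{ab}=\frac1\pi\int_\RR K_{ab}(\t)\,d\t\in[0,\infty].
\]
Since $K_{ab}(\t)=K_{ba}(-\t)$, the matrix $Z$ is symmetric. A zero $t+i\beta$ contributes $\sin\beta/(\cosh(\t-t)-\cos\beta)$ to $K_{ab}$, and $2(\pi-\beta)/\pi$ to $Z_{ab}$. A nonconstant $E_{ab}$ makes $Z_{ab}$ infinite. The zeros of $S_{\bar ab}$ are the points $t+i(\pi-\beta)$. Hence, if all $E_{ab}=1$, then $Z_{ab}+Z_{\bar ab}$ is twice the number of zeros of $S_{ab}$. If all entries of $Z$ are finite, the $S_{ab}$ are finite Blaschke products and $S$ is regular.

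Let $\e$ be as in the Introduction. By $Z\le2\e$ we mean that all $Z_{ab}$ are finite and $2\e-Z$ is positive semidefinite. The {\bf graph} of $S$ has vertex set $I$, with an edge (possibly a loop) between $a$ and $b$ when $S_{ab}$ is not constant. An index is {\bf active} if it lies on an edge. Note that $S_{ab}$ is constant if and only if $S_{a\bar b}$ is.

\section{Common arguments}\label{common}

\subsection{Commutation with the wedge-local field}

A {\bf form} $Y$ is a matrix of bounded operators $Y_{kl}:\H_l\to\H_k$. Put $\Theta(Y)=\int z^\dagger(x)Yz(x)\,dx$, so that
\begin{equation}\label{theta}
\frac1{j!}\Theta^j(Y)_{kl}=\binom kj^{1/2}\binom lj^{1/2}P\,(1^{\otimes j}\otimes Y_{k-j,l-j})\,P .
\end{equation}
Every entry of $e^{\pm\Theta}Y$ is a finite sum. The form $e^{-\Theta}Y$ collects the coefficients of the normal-ordered expansion of $Y$, cf.\ \cite{BC}.

\begin{lemma}\label{lm:forms}
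Let $F=e^{-\Theta}Y$. Then $Y$ commutes with all $\phi(\xi)$ if and only if $\phi^-(\xi)F=F\phi^+(\xi)$ for all $\xi$.
\end{lemma}
\begin{proof}
Consider families of forms $u=(u_a(\t))$ whose matrix elements are bounded sesquilinear maps $\H_k\times\H_l\to L^2(\RR\times I)$. Examples are $zY$, $Yz$, $z^\dagger Y$ and $Yz^\dagger$. Define
\begin{align*}
(\Theta_+u)_a(\t)&=\int S^{ac}_{bd}(\t'-\t)\,z^\dagger_c(\t')u_d(\t)z_b(\t')\,d\t',\\
(\Theta_-u)_a(\t)&=\int S^{cd}_{ab}(\t-\t')\,z^\dagger_c(\t')u_d(\t)z_b(\t')\,d\t'.
\end{align*}
Their matrix elements are Bochner integrals in $L^2$, since $\int\|z(x)\Phi\|\,\|z(x)\Phi'\|\,dx<\infty$ for $\Phi,\Phi'\in\F$. The relations \eqref{zf} give
\begin{align*}
z\,\Theta(Y)&=Yz+\Theta_+(zY),&\Theta(Y)z&=\Theta_+(Yz),\\
\Theta(Y)z^\dagger&=z^\dagger Y+\Theta_-(Yz^\dagger),&z^\dagger\Theta(Y)&=\Theta_-(z^\dagger Y).
\end{align*}
By induction $z\,\Theta^j(Y)=\Theta_+^j(zY)+j\Theta_+^{j-1}(Yz)$, and similarly for $\Theta^j(Y)z^\dagger$. Hence
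\begin{equation}\label{zF}
zF=e^{-\Theta_+}[z,Y],\qquad Fz^\dagger=e^{-\Theta_-}[Y,z^\dagger].
\end{equation}

Call a pair $(u,v)$ crossed if $\int\xi(\bar x+i\pi)u(x)\,dx=\int\xi(x)v(x)\,dx$ for all $\xi\in H^2$. Equivalently, the matrix elements of $u$ lie in the Hardy space of $-\pi<\im\z<0$, and $u_a(\t-i\pi)=v_{\bar a}(\t)$. The function $\t\mapsto S(\t'-\t)$ is bounded and holomorphic in that strip, and $S^{ac}_{bd}(\t'-\t+i\pi)=S^{c\bar d}_{\bar ab}(\t-\t')$. Thus $(\Theta_+u,\Theta_-v)$ is crossed whenever $(u,v)$ is. By \eqref{zF}, the pair $([z,Y],[Y,z^\dagger])$ is crossed if and only if $(zF,Fz^\dagger)$ is. This is the assertion.
\end{proof}

\subsection{Analyticity of wave functions}

Let $S$ be regular, $r=\kappa/5$, and $d(\z)=\min_{i\ne j}|\im(\z_i-\z_j)|$. Let $w_1,\dots,w_n$ be independent random points, uniform in the disc $|w|\le r$. For every $\z$ we have $\PP(d(\z+w)<t)\le Cn^2t$. Hence, for $n\ge2$,
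\begin{equation}\label{logd}
\EE\log\frac1{d(\z+w)}\le C\log n .
\end{equation}

\begin{lemma}\label{lm:analytic}
Let $S$ be regular, $n\ge2$, $A\in\M$ with $\|A\|\le1$, and $\psi=(\Delta^{1/4}A\Omega)_n$. Then $\psi$ extends holomorphically to the tube $|\im\z_j|<\kappa/2$ and satisfies \eqref{exch} there. Moreover,
\begin{align}
|\psi(\z)|&\le(C/d(\z))^{n/2}&&\text{if }\im\z_1<\dots<\im\z_n,\label{ordered}\\
\log|\psi(\z)|&\le Cn\log n+Cn^2&&\text{if all }|\im\z_j|\le r.\label{crude}
\end{align}
If $S$ is diagonal, then $n^2$ can be replaced by $k^2$ for a component with $k$ active indices.
\end{lemma}
\begin{proof}
Let $F=e^{-\Theta}A$ and $\Psi=(A\Omega)_n=F_{n0}\Omega$. By \eqref{theta}, $\|F_{kl}\|\le2^{(k+l)/2}$. Lemma \ref{lm:forms} gives
\[
\phi^-(\xi_l)\cdots\phi^-(\xi_1)F\Omega=F\phi^+(\xi_l)\cdots\phi^+(\xi_1)\Omega .
\]
Pair both sides with a product of $n-l$ creation operators applied to $\Omega$, and use $l!(n-l)!\le n!$. For each component of $\Psi$ we obtain
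\begin{equation}\label{multi}
\Big|\int e^{\lambda\cdot\nu}\hat\Psi(\nu)\prod_jg_j(\nu_j)\,d\nu\Big|\le2^{n/2}\prod_j\|g_j\|_2
\end{equation}
for $\lambda=\lambda^{(l)}$ and compactly supported $g_j\in L^2$. Multiplication of $g_j$ by $e^{it\nu_j}$ is isometric, so the three lines theorem extends \eqref{multi} to all $\lambda\in\Lambda_n$.

Suppose that the cube with center $\lambda$ and half-width $d/2$ lies in $\Lambda_n$. On the orthant where $\sgn\nu_j=\tau_j$, write
\[
e^{\lambda\cdot\nu}=e^{(\lambda+d\tau/2)\cdot\nu}\prod_je^{-d|\nu_j|/2}.
\]
Apply \eqref{multi} on each of the $2^n$ orthants. It follows that the inverse Fourier integrals of $\hat\Psi$ over the cubes $\max|\nu_j|\le R$ are bounded by $(C/d)^{n/2}$ on $\RR^n-i\lambda$, and converge there uniformly as $R\to\infty$. Their limit is holomorphic in the tube over the interior of $\Lambda_n$.

Let $G(\t)=\exp(-\sum\t_j^2)$. By dominated convergence and closedness of $e^{\lambda\cdot\nu}$, the vector $G\Psi$ lies in the domain of $e^{\lambda\cdot\nu}$ for all interior $\lambda$. By \eqref{exch} and regularity, it lies in that domain whenever the $\lambda_j$ are distinct and $|\lambda_j-\pi/2|<\kappa/2$. H\"older's inequality removes the condition that they be distinct. This proves the holomorphic extension and \eqref{ordered}. The relation \eqref{exch} continues analytically.

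Sorting the variables by \eqref{exch} costs at most $n^2$ bounded factors. In the diagonal case at most $k^2$ of them are nonconstant. Since $\log|\psi|$ is plurisubharmonic, $\log|\psi(\z)|\le\EE\log|\psi(\z+w)|$. Now \eqref{ordered} and \eqref{logd} give \eqref{crude}.
\end{proof}

\section{Strict locality through modular nuclearity}\label{nuclearity}

Let $\Xi_n(s)$ be the $n$-particle part of $\Xi(s)$. For $\|A\|\le1$ put $\psi_s=\Xi_n(s)A=e^{-sH}\psi$. We write $|\nu|_1=\sum|\nu_j|$ and $|\t|_1=\sum|\t_j|$. Constants in this Section may depend on $s$. Summing \eqref{crude} over the $2^n$ shifts $(\pm r,\dots,\pm r)$, and using $|\t|\le\cosh\t$, we obtain
\begin{equation}\label{weights}
\|e^{r|\nu|_1}\psi_s\|\le e^{Cn^2},\qquad\|e^{sm_0|\t|_1/2}\psi_s\|\le\|\psi_{s/2}\|\le1 .
\end{equation}
This also holds for $n=1$, where $\psi$ is a Hardy function on $|\im\z|<\pi/2$. We shall use H\"older's inequality in the form
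\begin{equation}\label{holder}
\|e^{tb|\nu|_1}\Psi\|\le\|\Psi\|^{1-t}\|e^{b|\nu|_1}\Psi\|^t,\qquad0\le t\le1 .
\end{equation}

\subsection{Large distances}

The first step is to show that $S$-symmetric functions are essentially no more numerous than symmetric ones.

\begin{lemma}\label{lm:count}
Let $b,b'>0$. Let $T$ be a linear map from a Banach space to $\H_n$ such that $e^{b|\nu|_1}T$ and $e^{b'|\t|_1}T$ have norm at most $M$. Then $T$ is nuclear, and
\[
\|T\|_1\le\sqrt2\,M\,\Gamma^n\exp\big(4\sqrt{n|I|/(bb')}\big),
\]
where $\Gamma=|I|$ in general and $\Gamma=1$ if $S$ is diagonal.
\end{lemma}
\begin{proof}
Let $\mathcal E\subset\H_n$ be the Hilbert space with squared norm $\|e^{b|\nu|_1}\Psi\|^2+\|e^{b'|\t|_1}\Psi\|^2$. Its embedding into $\H_n$ is compact by Rellich's criterion. Let $s_j$ be the singular values of the embedding, and choose $\Psi_j$ orthonormal in $\H_n$ with $\|\Psi_j\|_{\mathcal E}=1/s_j$. Then $\|T\|_1\le\sqrt2M\sum s_j$.

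By Jensen's inequality, both $\<\Psi_j,b|\nu|_1\Psi_j\>$ and $\<\Psi_j,b'|\t|_1\Psi_j\>$ are at most $-\log s_j$. Let $h=\frac12(b|\nu|+b'|\t|)$ on $L^2(\RR)$, as a form sum. A second use of Jensen's inequality gives $s_j\le\<\Psi_j,(e^{-h})^{\otimes n}\Psi_j\>$. Therefore
\[
\sum_js_j\le\|P(e^{-h/2})^{\otimes n}\|_2^2 .
\]
The kernel of $e^{-h/2}$ is nonnegative by the Trotter formula, since $e^{-t|\nu|}$ is convolution with the Poisson kernel. The factors $S$ in $P$ are unitary. So the right side is at most $|I|^n$ times the trace of $(e^{-h})^{\otimes n}$ on the symmetric tensor power of $L^2(\RR)$. If $S$ is diagonal, the factors are phases, and it is at most the trace on the symmetric tensor power of $L^2(\RR\times I)$.

Let $k_i\le1$ be the eigenvalues of $e^{-h}$ on $L^2(\RR\times I)$. For every $\eta>0$, both traces are bounded by
\[
e^{\eta n}\prod_i(1-e^{-\eta}k_i)^{-1}\le\exp\Big(\eta n+\frac1\eta\sum_ik_i\Big).
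\]
The Golden-Thompson inequality gives $\sum k_i\le8|I|/(\pi bb')$. It remains to optimize $\eta$.
\end{proof}

\begin{theorem}\label{th:large}
For every regular S-matrix, $\Xi(s)$ is nuclear for all sufficiently large $s$.
\end{theorem}
\begin{proof}
By \eqref{weights} and \eqref{holder}, $\|e^{r|\nu|_1/n}\psi_1\|\le C^n$. Lemma \ref{lm:count} with $b=r/n$ gives $\|\Xi_n(1)\|_1\le C^n$. Hence $\|\Xi_n(s)\|_1\le C^ne^{-(s-1)m_0n}$ for $s\ge1$, which is summable for large $s$.
\end{proof}

\subsection{Repulsion between rapidities}

At small distances we need an additional gain. It comes from the zeros of $\psi$ at coinciding rapidities, and it competes with the growth of the factors $S$ off the real line. We write $\hat K(\nu)=\int K(\t)e^{-i\nu\t}d\t$ and consider two hypotheses.
\begin{itemize}
\item[(D)] $S$ is diagonal and $Z\le2\e$.
\item[(S)] $S$ is regular and $S(0)=-1$. There is a bounded holomorphic function $\sigma$ on $|\im\z|<\kappa$ with $\overline{\sigma(\t)}=\sigma(\t)^{-1}=\sigma(-\t)$ and
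\[
\|S(\z)v\|\ge|\sigma(\z)|\,\|v\|\qquad\text{for all $v$ and }0\le\im\z<\kappa .
\]
The function $K=-i\sigma'/\sigma$ is integrable and satisfies
\begin{equation}\label{gap}
1-\frac{\hat K(\nu)}{2\pi}\ge c\min(\nu^2,1).
\end{equation}
\end{itemize}

In case (D), an index with $\e_a=0$ gives a nonpositive diagonal entry of $2\e-Z$. Positive semidefiniteness then forces its whole row to vanish. So active indices have $S_{aa}(0)=-1$, and $\|Z\|\le2$. Since $K_{ab}$ is nonnegative and integrable, $|\hat K_{ab}(\nu)|\le\pi Z_{ab}(1-c\min(\nu^2,1))$. Thus \eqref{gap} also holds in case (D), as an inequality for the Hermitian matrix $\hat K(\nu)$.

In case (D) we let $\psi$ denote a component with indices $a_1,\dots,a_n$, of which $k$ are active, and put $\sigma_{ab}=S_{ab}$. In case (S) we let $\psi$ be the whole vector and put $k=n$. There we regard all $a_j$ as one active index $a$, with $\sigma_{aa}=\sigma$ and $K_{aa}=K$.

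\begin{proposition}\label{pr:repulsion}
Assume {\rm(D)} or {\rm(S)}. Let $n\ge2$ and $L\ge1$. For $\t\in[-L,L]^n$,
\[
\log|\psi(\t)|\le Cn\log n-ck^2/L^3 .
\]
\end{proposition}
\begin{proof}
Sums and products below run over the $k$ active positions. The functions $\sigma_{ab}$ have no zeros in $|\im\z|<\kappa$, so we can put
\[
\tilde\psi(\z)=\psi(\z)\prod_{i<j}\sigma_{a_ia_j}(\z_j-\z_i)^{-1/2}.
\]
In case (D), \eqref{exch} shows that $|\tilde\psi|$ is invariant under simultaneous permutations of variables and indices. In case (S), it shows that $|\tilde\psi|$ does not decrease when two adjacent variables are put in increasing order of their imaginary parts. In both cases we can sort the variables and apply \eqref{ordered}. This gives
\begin{equation}\label{tilde}
\log|\tilde\psi(\z)|\le\frac n2\log\frac C{d(\z)}+\sum_{i<j}\ell_{a_ia_j}(\z_j-\z_i),
\end{equation}
where $\ell_{ab}(\z)=-\frac12\sgn(\im\z)\log|\sigma_{ab}(\z)|$. The function $\ell_{ab}$ vanishes on $\RR$ and is harmonic elsewhere. Near $\RR$ it behaves like $\frac12K_{ab}(\re\z)|\im\z|$. Its Laplacian is therefore the measure $K_{ab}(\t)d\t$ on $\RR$.

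By \eqref{exch}, $\psi$ vanishes on $\z_i=\z_j$ if $a_i=a_j$ is active. Hence
\[
G(\z)=\tilde\psi(\z)\prod_{i<j,\ a_i=a_j}(\z_j-\z_i)^{-1}
\]
is holomorphic, and $\log|G(\t)|\le\EE\log|G(\t+w)|$. The law of $w_j-w_i$ is rotation invariant. Put $R=|w_2-w_1|\le1$ and $g(\t)=\EE\log^+(R/|\t|)$. For real $\t$, Jensen's formula gives
\[
\EE\log|\t+w_2-w_1|=\log|\t|+g(\t),\qquad
\EE\,\ell_{ab}(\t+w_2-w_1)=\frac1{2\pi}(K_{ab}*g)(\t).
\]
Together with \eqref{tilde} and \eqref{logd}, this yields, for distinct $\t_j$,
\begin{equation}\label{energy}
\log|\psi(\t)|\le Cn\log n-\tfrac12Q(g),\qquad
Q(f):=\sum_{i\ne j}\Big(\delta_{a_ia_j}f-\frac{K_{a_ia_j}*f}{2\pi}\Big)(\t_j-\t_i).
\end{equation}

To bound $Q(g)$, let $\tau_t(\t)=(1-|\t|/t)_+$. From $\log^+(R/|\t|)=\tau_R(\t)+\int_0^R\tau_t(\t)\,dt/t$ we get
\[
g=\int_0^1\tau_t\,d\mu(t),\qquad d\mu(t)=\PP(R\in dt)+\PP(R>t)\,\frac{dt}t .
\]
Since the $K_{ab}$ are bounded, $Q(\tau_t)\ge-Cn^2t$. So the range $t\le1/n$ contributes at least $-Cn$ to $Q(g)$.

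For $t>1/n$ we add the terms $i=j$, at the cost $Cn$, and pass to Fourier transforms. Let $\rho_a(\nu)=\sum_{a_j=a}e^{i\nu\t_j}$. Then
\[
Q(\tau_t)\ge-Cn+\frac1{2\pi}\int\hat\tau_t(\nu)\Big\<\rho(\nu),\Big(1-\frac{\hat K(\nu)}{2\pi}\Big)\rho(\nu)\Big\>\,d\nu .
\]
The integrand is nonnegative by \eqref{gap}. For $|\nu|\le1/L$ we have $\hat\tau_t(\nu)\ge t/2$ and $\re\sum_a\rho_a(\nu)\ge k/2$. Hence $Q(\tau_t)\ge-Cn+ctk^2/L^3$. Finally, $\mu((1/n,1])\le1+\log n$, and $\int_{1/n}^1t\,d\mu\ge c$ for large $n$. Thus $Q(g)\ge-Cn\log n+ck^2/L^3$. The finitely many remaining $n$ are covered by enlarging $C$.
\end{proof}

\subsection{Arbitrary distances}

\begin{theorem}\label{th:all}
Under {\rm(D)} or {\rm(S)}, the triple $(\M,U,\Omega)$ satisfies modular nuclearity. Hence it is wedge-split and strictly local.
\end{theorem}
\begin{proof}
Fix $s>0$. Each $\Xi_n(s)$ is nuclear by \eqref{weights} and Lemma \ref{lm:count}, so we may assume that $n$ is large. Let $\psi_{s,k}$ be the part of $\psi_s$ with $k$ active indices, and take $L=3\log n$. Outside $[-L,L]^n$ we have $H\ge m_0n^3/2$, so the norm of $\psi_s$ there is at most $e^{-sm_0n^3/4}$. Proposition \ref{pr:repulsion} and Lemma \ref{lm:analytic} give
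\begin{equation}\label{two}
\|\psi_{s,k}\|\le e^{Cn\log n-ck^2/\log^3n},\qquad
\|e^{r|\nu|_1}\psi_{s,k}\|\le e^{Cn\log n+Ck^2}.
\end{equation}

In case (S) we have $k=n$. By \eqref{holder} with $t=1/n$ and by \eqref{weights}, Lemma \ref{lm:count} applies with $b=r/n$ and $M=e^{-cn^2/\log^3n}$. The factor that it introduces is $C^n$. Hence $\sum_n\|\Xi_n(s)\|_1<\infty$.

In case (D), apply \eqref{holder} to \eqref{two} with $t=c_1/\log^3n$. For small $c_1>0$, the terms containing $k^2$ have a nonpositive sum. Summing over $k$, we obtain $\|e^{tr|\nu|_1}\psi_s\|\le e^{Cn\log n}$. Now apply \eqref{holder} again, this time with $\|\psi_s\|\le1$:
\[
\|e^{|\nu|_1/\sqrt n}\psi_s\|\le\exp(C\sqrt n\log^4n).
\]
Lemma \ref{lm:count} with $\Gamma=1$ gives $\|\Xi_n(s)\|_1\le\exp(Cn^{3/4})$. Therefore $\|\Xi_n(2s)\|_1\le\exp(Cn^{3/4}-sm_0n)$, which is summable. Since $s$ was arbitrary, the proof is complete.
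\end{proof}

\section{Failure of strict locality}\label{failure}

In this Section $S$ is diagonal, not necessarily regular, and $Z\le2\e$ fails. Then it fails on some connected component $I_0$ of the graph, which we fix. Every index in $I_0$ is active.

We shall construct exponentially many $n$-particle vectors whose Wick polynomials act almost like one creation plus one annihilation operator. Pairing these operators across a small double cone will reproduce the vacuum projection.

\subsection{Wick polynomials}

Let $\D_n$ be the space of $\Psi\in\H_n$ for which all shifts $\Psi^{(l)}=\Psi(\,\cdot-i\lambda^{(l)})$ exist in $L^2$. Put
\[
\tn\Psi=\max_l\|\Psi^{(l)}\|,\qquad\Psi^*=J\Psi^{(n)}.
\]
Then $\Psi^*\in\D_n$ and $\|(\Psi^*)^{(l)}\|=\|\Psi^{(n-l)}\|$. For $s\ge0$, the operator $U(s)$ preserves $\D_n$ and each norm $\|\Psi^{(l)}\|$. In a vector of $J\D_n$, the last $l$ variables can be shifted by $+i\pi$.

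We need two facts about $P$. For $v\in\H_m\otimes\H_{m'}$, the vector $Pv$ is an average over shuffles. Each term is $v$, evaluated on two complementary increasing subsequences of the variables, times some factors $S(x_i,x_j)$ with $i<j$. These factors are bounded by $1$ in the tube $\RR^{m+m'}-i\Lambda_{m+m'}$. Hence
\begin{equation}\label{shuffle1}
\tn{Pv}\le\max_{l,l'}\big\|v\big(\,\cdot-i(\lambda^{(l)},\lambda^{(l')})\big)\big\|
\end{equation}
whenever the shifts on the right exist. In particular $\D_n$ is dense in $\H_n$, and the same holds within each subspace with prescribed multiplicities of the indices.

Next, let $u\in\H_k\otimes\H_{k'}$ with $k+k'=m+m'$. Grouping the shuffles by double cosets gives
\begin{equation}\label{shuffle2}
\binom{m+m'}m\<u,Pv\>=\sum\binom k{|\beta|}\binom{k'}{|\gamma|}\int\overline{u(\alpha,\beta;\gamma,\delta)}\,S(\beta,\gamma)\,v(\alpha,\gamma;\beta,\delta).
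\end{equation}
Here $\alpha,\beta,\gamma,\delta$ are strings of variables, the sum runs over their possible lengths, and $S(\beta,\gamma)=\prod_{x\in\beta,y\in\gamma}S(x,y)$.

For $\Psi\in\D_n$ define the {\bf Wick polynomial} $W(\Psi)=\sum_{l=0}^nW_l(\Psi)$ on $\F$ as follows. For $\Phi\in\H_m$ we put $W_l(\Psi)\Phi=0$ if $l>m$, and otherwise
\begin{equation}\label{wick}
\begin{aligned}
W_l(\Psi)\Phi&=\Big[\binom nl\binom ml\binom{m+n-2l}{n-l}\Big]^{1/2}P\Upsilon,\\
\Upsilon(\mathbf x;\mathbf y)&=\int\Phi(\mathbf x,\bar u_l,\dots,\bar u_1)\,\Psi^{(l)}(u_1,\dots,u_l,\mathbf y)\,d\mathbf u .
\end{aligned}
\end{equation}

\begin{lemma}\label{lm:wick}
On $\F$ we have $W(\Psi)^*=W(\Psi^*)$ and $W(U(s)\Psi)=U(s)W(\Psi)U(s)^*$ for $s\ge0$. For $B\in\M'$ and $\Phi,\Phi'\in\F$,
\[
\<W(\Psi)^*\Phi',B\Phi\>=\<\Phi',BW(\Psi)\Phi\>.
\]
\end{lemma}
\begin{proof}
By \eqref{theta}, $W(\Psi)=e^\Theta F$, where the only nonzero entries of $F$ are
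\[
(F_{n-l,l}\Phi)(\mathbf y)=\binom nl^{1/2}\int\Phi(\bar u_l,\dots,\bar u_1)\Psi^{(l)}(\mathbf u,\mathbf y)\,d\mathbf u .
\]
The first two identities follow from these kernels, because $\Theta$ commutes with adjoints and translations.

The kernel is $S$-symmetric in $\mathbf u$ and in $\mathbf y$, so this formula does not change if a non-symmetric $\Phi$ is replaced by $P\Phi$. Shifting the variable $u_{l+1}$ and using $(l+1)\binom n{l+1}=(n-l)\binom nl$, we obtain $\phi^-(\xi)F=F\phi^+(\xi)$. By Lemma \ref{lm:forms}, $W(\Psi)$ commutes with the fields on $\F$.

The power series of a product $e^{i\phi(\xi_1)}\cdots e^{i\phi(\xi_k)}$ converges absolutely on $\F$ by the particle number bounds. This proves the last identity for such products. Their span is weakly dense in $\M'$.
\end{proof}

\subsection{Clusters of particles}

We first solve the exchange relation by functions whose modulus is the same on both edges of the strip. They play the role of the minimal form factors of \cite{KW}. We write $f\asymp g$ if $cg\le f\le Cg$, and put $e_{ab}=\e_a\delta_{ab}$.

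\begin{lemma}\label{lm:pair}
There is a symmetric matrix $Z^0$ on $I_0$, with finite nonnegative entries and connected graph, for which $Z^0\le2\e$ fails. There are also functions $h_{ab}$, holomorphic in $0<\im\z<\pi$ and continuous up to the boundary, such that
\begin{gather*}
h_{ab}(\t)=(-1)^{e_{ab}}S_{ab}(\t)h_{ba}(-\t),\\
|h_{ab}(\t+i\pi)|=|h_{ab}(\t)|\asymp e^{-Z^0_{ab}|\t|/2},\qquad
|h_{ab}(\t+i\lambda)|\le Ce^{-Z^0_{ab}|\t|/2}.
\end{gather*}
\end{lemma}
\begin{proof}
We first remove the singular factors \eqref{sing}. Put $G_{ab}=1-E_{ab}/2$ and $E'_{ab}=(E_{ab}-\frac12)/G_{ab}$. The function $E'_{ab}$ is inner, and it has nonzero limits at both ends of the line $\im\z=\pi/2$. So it is a Blaschke product. Its phase increases by an infinite amount along $\RR$ if $E_{ab}\neq1$. With the Blaschke product $B_{ab}=S_{ab}E'_{ab}/E_{ab}$ we have
\[
S_{ab}(\t)=B_{ab}(\t)\frac{G_{ab}(\t)}{G_{ba}(-\t)},\qquad|G_{ab}(\t+i\pi)|=|G_{ab}(\t)|,\qquad\tfrac12\le|G_{ab}|\le\tfrac32 .
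\]
The phase of $B_{ab}$ increases by $\pi Z_{ab}$ along $\RR$.

Let $B^0_{ab}$ contain the finitely many zeros of $B_{ab}$ with $|\re\z|\le T$, and let $B^+_{ab}$ contain those with $\re\z>T$. The zeros of $B_{ab}$ and $B_{ba}$ correspond under $\z\mapsto-\bar\z$. Hence $B_{ab}(\t)=B^0_{ab}(\t)B^+_{ab}(\t)/B^+_{ba}(-\t)$ up to a constant. Define $K^0$ and $Z^0$ from $B^0$ as $K$ and $Z$ were defined from $S$. The entries of $Z^0$ increase to those of $Z$ as $T\to\infty$. So $Z^0$ has the required properties for large $T$.

Now put
\[
h_{ab}(\z)=G_{ab}(\z)B^+_{ab}(\z)\exp\Big(-\frac1{2\pi}\int K^0_{ab}(t)\log\big(-i\sinh(\z-t)\big)\,dt\Big).
\]
The function $K^0_{ab}$ is bounded, decays exponentially and has integral $\pi Z^0_{ab}$. This gives the statements about $|h_{ab}|$.

On $\RR$, the exponential has the phase $\frac14\int K^0_{ab}(t)\sgn(\t-t)\,dt$, whose derivative is $K^0_{ab}/2$. It is complex conjugated under $(a,b,\t)\mapsto(b,a,-\t)$. Therefore $h_{ab}(\t)=c_{ab}S_{ab}(\t)h_{ba}(-\t)$, with constants satisfying $c_{ab}c_{ba}=1$. For $a\ne b$ we absorb the constant into one of $h_{ab},h_{ba}$. For $a=b$, evaluation at $\t=0$ gives $c_{aa}=S_{aa}(0)$.
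\end{proof}

Write $\bar\t=\frac1n\sum\t_j$.

\begin{proposition}\label{pr:cluster}
There are constants $\delta,c_*,C_0>0$ and positive integers $v_a$, $a\in I_0$, with the following property. Let $q$ be a large integer, $n_a=qv_a$ and $n=\sum n_a$. Then there are orthonormal vectors $\Psi_1,\dots,\Psi_D\in\D_n$, with $D\ge2^{\delta n-1}$, such that
\begin{enumerate}
\item[(1)] each $\Psi_k$ contains exactly $n_a$ particles of each index $a\in I_0$;
\item[(2)] $\Psi_k(\t-i\lambda\one)=e^{\lambda^2+2i\lambda\bar\t}\Psi_k(\t)$ for real $\lambda$;
\item[(3)] $\binom nl^4\|\Psi_k^{(l)}\|\le e^{-c_*n}$ for $0<l<n$;
\item[(4)] the measure $|\Psi_k|^2$ gives mass at least $1/2$ to the set $\{H\le C_0n\}$.
\end{enumerate}
\end{proposition}
\begin{proof}
{\em Step 1: a confining potential.}
Let $M=Z^0/2-\e$ on $I_0$. Its top eigenvalue is positive, and by the Perron-Frobenius theorem it has a strictly positive eigenvector. Rational approximation gives positive integers $v_a$ with $(Mv)_a>0$ for all $a$.

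Consider $n$ real points $\t_j$, of which $n_a$ carry the index $a$, and put $\Sigma=\sum_{i<j}|\t_i-\t_j|$. Let $x_a(t)$ be the proportion of the points with index $a$ that lie to the left of $t$. Then $\sum_{i<j}M_{a_ia_j}|\t_i-\t_j|$ is the integral over $t$ of
\[
\sum_{a,b}M_{ab}n_an_bx_a(1-x_b)=\sum_{a,b}M_{ab}n_an_b\,x_a(1-x_a)+\frac12\sum_{a\ne b}M_{ab}n_an_b(x_a-x_b)^2 .
\]
The same formula with all $M_{ab}$ replaced by $1$ represents $\Sigma$. Since $Mv$ is strictly positive and the graph is connected, there is $c_0\in(0,1]$, independent of $q$, such that
\begin{equation}\label{confine}
\sum_bM_{ab}n_b\ge c_0n,\qquad\sum_{i<j}M_{a_ia_j}|\t_i-\t_j|\ge c_0\Sigma .
\end{equation}

{\em Step 2: the vectors.}
Put $\delta=c_0/16$. Let $Q$ run over the symmetric linear combinations of the functions $e^{2k\cdot\t}$ with $k\in\ZZ^n$, $\sum k_j=0$ and $|k_j|\le\delta n$. This space has dimension at least $2^{\delta n-1}$: for each subset of $\{1,\dots,\lfloor\delta n\rfloor\}$, take as the nonzero $k_j$ its elements and their negatives. On index strings with the multiplicities $n_a$, define
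\[
\Psi=e^{-\bar\t^2}\,Q(\t)\prod_{i<j}\sinh^{e_{a_ia_j}}(\t_j-\t_i)\;h_{a_ia_j}(\t_j-\t_i)\cosh^{c_0}\frac{\t_j-\t_i}4 .
\]
Put $\Psi=0$ on all other strings. These functions satisfy \eqref{exch}, (1) and (2). We shall prove (3) and (4) for every normalized $\Psi$ of this form. Any orthonormal basis of the space will then do.

Fix an index string. Let $\Pi$ be the product of $Q$ and the factors $\sinh$. It is a Laurent polynomial in the $e^{\t_j}$, of degree at most $2\delta n+\e_{a_j}n_{a_j}\le2n$ in $e^{\pm\t_j}$. Let $\|\Pi\|_*$ be the largest modulus of its coefficients. Each monomial of $Q$ is at most $e^{4\delta\Sigma}$, because $n\sum|\t_j-\bar\t|\le2\Sigma$. Thus \eqref{confine} gives
\begin{equation}\label{upper}
|\Psi(\t-i\lambda)|\le e^{Cn^2}\|\Pi\|_*\,e^{-\bar\t^2-c_0\Sigma/2},\qquad\lambda\in\Lambda_n .
\end{equation}
Hence $\Psi\in\D_n$. Since $Q$ is $i\pi$-periodic in each variable, Lemma \ref{lm:pair} gives the identity
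\begin{equation}\label{gain}
|\Psi^{(l)}(\t)|=e^{(\pi l/n)^2}|\Psi(\t)|\prod_{i\le l<j}\Big(1-\frac1{2\cosh^2((\t_j-\t_i)/4)}\Big)^{c_0/2}.
\end{equation}

{\em Step 3: concentration.}
Regard $|\Psi|^2$ as a probability density. We claim that, for some $L$ independent of $n$ and $\Psi$,
\begin{equation}\label{conc}
\PP\big(\max_j|\t_j-\bar\t|>L\big)\le e^{-8n}
\end{equation}
for all large $n$. We use the elementary inequality
\begin{equation}\label{bern}
\max_k|c_k|\le C^n\Big\|\sum_{|k|\le2n}c_ke^{k\t}\Big\|_{L^2[0,1]},
\end{equation}
which follows by expanding in Legendre polynomials in the variable $e^\t$. Applied in each variable, it shows that the norm of $\Psi$ on $[0,1]^n$ is at least $e^{-Cn^2}\|\Pi\|_*$. By \eqref{upper}, there is $C_1$ with $\PP(\Sigma>C_1n^2)\le e^{-n^2}$.

The variable $\bar\t$ is Gaussian and independent of the differences $\t_i-\t_j$. The density of the differences is proportional to the translation invariant function $|e^{\bar\t^2}\Psi|^2$. Fix $j$, put $a=a_j$, and condition on the differences of the other variables. Translate so that these variables have mean zero. Outside an event of probability $e^{-n^2}$ they satisfy $\sum_{i\ne j}|\t_i|\le Cn$.

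Now use $\big||\t_j-\t_i|-|\t_j|\big|\le|\t_i|$. As a function of $\t_j$, and up to a factor independent of $\t_j$, the modulus $|e^{\bar\t^2}\Psi|$ lies within a factor $C^n$ of
\[
|\Pi(\t)|\exp\Big(-|\t_j|\sum_{i\ne j}\big(Z^0_{aa_i}/2-c_0/4\big)\Big).
\]
By \eqref{bern}, the degree bound and \eqref{confine}, the conditional density of $\t_j$ is at most $C^ne^{-c_0n|\t_j|}$ for large $n$. Since $|\t_j-\bar\t|\le|\t_j|$ in this normalization, a union bound over $j$ proves \eqref{conc} for large $L$.

{\em Step 4: conclusion.}
By \eqref{gain} and \eqref{conc},
\[
\|\Psi^{(l)}\|\le e^{\pi^2}\big(e^{-cl(n-l)}+e^{-4n}\big).
\]
We have $\binom nl\le\min(2^n,n^{\min(l,n-l)})$ and $l(n-l)\ge\frac n2\min(l,n-l)$, so (3) follows. Finally $\PP(|\bar\t|\le1)>0.9$. With \eqref{conc}, this gives (4) with $C_0=\max_am_a\cdot\cosh(L+1)$.
\end{proof}

\subsection{Approximating the vacuum projection}

For fixed $p$, we write $\mathrm{poly}(n)$ for a quantity bounded by a polynomial in $n$.

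\begin{lemma}\label{lm:error}
Let $\Psi_1,\dots,\Psi_D\in\D_n$ be pairwise orthogonal, satisfy $\tn{\Psi_k}\le e^{\pi^2}$, and have property {\rm(3)} above. Let $m\le n+p$, and let $\Phi_k\in J\D_m$ with $\tn{J\Phi_k}\le1$. Then, for $l<n$,
\[
\Big\|\sum_kW_l(\Psi_k)\Phi_k\Big\|^2\le\mathrm{poly}(n)\big(D^2e^{-c_*n}+D\big).
\]
\end{lemma}
\begin{proof}
Let $\Upsilon$ be the sum over $k$ of the functions in \eqref{wick}. By \eqref{shuffle2}, the left side equals
\[
\sum_j\binom nl\binom{n-l}j\binom ml\binom{m-l}j\,E_j,\qquad
E_j=\int\overline{\Upsilon(\alpha,\beta;\gamma,\delta)}\,S(\beta,\gamma)\,\Upsilon(\alpha,\gamma;\beta,\delta),
\]
where $|\beta|=|\gamma|=j$. The coefficient of $E_j$ is at most $(n+p)^p\max\{\binom nl,\binom n{l+j}\}^4$.

We bound $E_j$ in two ways. First,
\[
|E_j|\le\|\Upsilon\|^2\le D^2\max_k\|\Psi_k^{(l)}\|^2 .
\]
Second, we shift the contours of all variables in $\beta$ by $-i\pi$. The factor $S(\beta,\gamma)$ is holomorphic along the way and unimodular at the end. In the last factor, $\Psi_k^{(l)}$ becomes $\Psi_k^{(l+j)}$. In the first factor, $\beta$ is shifted by $+i\pi$ under the complex conjugation. To see that this is allowed, move the shift of $\mathbf u$ in \eqref{wick} from $\Psi_k$ to $\Phi_k$. Then the last $l+j$ variables of $\Phi_k$ are shifted by $+i\pi$, and $\Psi_k$ is unshifted. Hence
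\[
|E_j|\le e^{\pi^2}D^2\max_k\|\Psi_k^{(l+j)}\|.
\]

If one of $\binom nl$ and $\binom n{l+j}$ exceeds $1$, use the bound belonging to the larger one, together with (3). Otherwise $l=0$ and $\Upsilon=\sum\Phi_k\otimes\Psi_k$. Then $|E_j|\le\|\Upsilon\|^2\le e^{2\pi^2}D$ by orthogonality.
\end{proof}

\begin{theorem}\label{th:trivial}
For all sufficiently narrow double cones $O$, the space $\A(O)\Omega$ is orthogonal to every state containing a particle with index in $I_0$. If $I_0=I$, then $\A(O)=\CC1$.
\end{theorem}
\begin{proof}
Take the vectors of Proposition \ref{pr:cluster}, and fix $s>0$ with
\begin{equation}\label{small}
4C_0s<\min(c_*,\delta\log2).
\end{equation}
Put
\[
\chi_k=U(s)\Psi_k,\qquad R_k=W(\chi_k),\qquad L_k=JR_kJ,\qquad X_n=\sum_kR_kL_k .
\]
Let $A\in\M_{-s}\cap\M_s'$. By Lemma \ref{lm:wick}, $A$ commutes weakly on $\F$ with $R_k$ and with $L_k$. Thus
\begin{equation}\label{commute}
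\<X_n^*\Omega,A\Phi\>=\<\Omega,AX_n\Phi\>,\qquad\Phi\in\F .
\end{equation}
By (2) and (4),
\[
\omega_n:=\sum_k\|\Delta^{1/4}\chi_k\|^2=e^{\pi^2/2}\sum_k\|e^{-sH}\Psi_k\|^2\ge\tfrac12De^{-2C_0sn}.
\]
Therefore \eqref{small} implies
\begin{equation}\label{negligible}
\mathrm{poly}(n)\big(De^{-c_*n/2}+\sqrt D\big)=o(\omega_n).
\end{equation}
By (2) and (3), both families $(\chi_k)$ and $(\chi_k^*)$ satisfy the hypotheses of Lemma \ref{lm:error}.

Fix $p\ge0$ and $\Phi\in J\D_p$, and let $n>p$. By \eqref{wick} and \eqref{shuffle1}, the components of $L_k\Phi$ lie in spaces $J\D_m$ with $m\le n+p$. Their norms $\tn{J\,\cdot\,}$ are $\mathrm{poly}(n)$. By Lemma \ref{lm:error} and \eqref{negligible}, replacing $R_k$ by $W_n(\chi_k)$ changes $X_n\Phi$ by $o(\omega_n)$.

The norm of $W_n(\chi_k)$ on vectors with at most $n+p$ particles is $\mathrm{poly}(n)$. Also $\|W_l(\chi_k)J\Phi\|\le\mathrm{poly}(n)e^{-c_*n}$ for $1\le l\le p$. Hence
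\[
X_n\Phi=\sum_kW_n(\chi_k)\,JW_0(\chi_k)J\Phi+o(\omega_n).
\]
The sum lies in $\H_p$. Its inner product with a unit vector $\Phi'\in\H_p$ is
\[
\sum_k\binom{n+p}p\big\<\Phi'\otimes\chi_k^*,\,P(J\chi_k\otimes\Phi)\big\>.
\]
By \eqref{shuffle2}, this equals
\[
\sum_k\sum_{j=0}^p\binom pj\binom nj\int\overline{\Phi'(\alpha,\beta)\,\chi_k^*(\gamma,\delta)}\;S(\beta,\gamma)\,(J\chi_k)(\alpha,\gamma)\,\Phi(\beta,\delta),
\]
where $|\alpha|=|\delta|=j$. In each integral, $\gamma$ can be shifted upward by any amount up to $\pi$.

For $j\ge1$, the shift by $i\pi$ bounds the integral by $\|(\chi_k^*)^{(n-j)}\|\,\|\chi_k^{(n-j)}\|\,\|\Phi\|$. These terms contribute $o(\omega_n)$, uniformly in $\Phi'$. For $j=0$, we shift by $i\pi/2$. Both $\chi_k^*$ and $J\chi_k$ then become $J\Delta^{1/4}\chi_k$. We conclude that
\begin{equation}\label{limit}
\|\omega_n^{-1}X_n\Phi-f_n\Phi\|\to0,\qquad f_n(\beta)=\int S(\beta,\gamma+i\pi/2)\,d\mu_n(\gamma),
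\end{equation}
where $\mu_n$ is the probability measure with density $\omega_n^{-1}\sum_k|J\Delta^{1/4}\chi_k|^2$. Note that $|f_n|\le1$.

Suppose that $\beta$ contains a particle with index $a\in I_0$. Choose $b\in I_0$ with $S_{a\bar b}$ nonconstant. We have
\[
\mu_n(H>2C_0n)\le e^{\pi^2/2}De^{-4C_0sn}/\omega_n\to0 .
\]
On the complementary set, at least $n_b/2$ particles of $\gamma$ with index $\bar b$ have rapidities in a fixed compact interval. By the maximum principle, $|S_{a\bar b}|$ is bounded away from $1$ on compact parts of the line $\im\z=\pi/2$. Hence $f_n(\beta)\to0$. If $\Phi$ is supported on such strings $\beta$, dominated convergence gives $\omega_n^{-1}X_n\Phi\to0$.

For $p=0$, the computation above gives $\<\Omega,X_n\Omega\>=\omega_n$. Moreover $X_n^*\Omega=J\sum_kW(\chi_k^*)J\chi_k^*$. By Lemma \ref{lm:error}, the terms with $l<n$ in this sum are $o(\omega_n)$. The term $l=n$ is the vacuum component, which equals $\omega_n\Omega$. So $\omega_n^{-1}X_n^*\Omega\to\Omega$.

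Dividing \eqref{commute} by $\omega_n$ and passing to the limit, we get $\<A^*\Omega,\Phi\>=0$. The vectors $\Phi$ considered are total among the states containing a particle with index in $I_0$. By covariance, this proves the first assertion for all widths up to $2s$. If $I_0=I$, then $A^*\Omega\in\CC\Omega$. Since $\Omega$ is separating, $A$ is a scalar.
\end{proof}

Theorems \ref{th:large}, \ref{th:all} and \ref{th:trivial} combine to give the classification.

\begin{theorem}\label{th:main}
For the Borchers triple of a diagonal S-matrix, the following are equivalent:
\begin{enumerate}
\item[(a)] it satisfies modular nuclearity;
\item[(b)] it is wedge-split;
\item[(c)] it is strictly local;
\item[(d)] $Z\le2\e$.
\end{enumerate}
If these conditions fail and the graph of $S$ is connected, then $\A(O)=\CC1$ for all sufficiently narrow double cones. If $S$ is regular, then in either case $\Omega$ is cyclic for $\A(O)$ for all sufficiently wide double cones.
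\end{theorem}

\section{Applications to concrete models}\label{examples}

\subsubsection*{Scalar models}

Let $I$ have one element. The zeros of $S$ are invariant under $\z\mapsto-\bar\z$ and $\z\mapsto i\pi-\z$, and a zero at $i\pi/2$ has even order. So $Z$ is even or infinite. The condition $Z\le2\e$ leaves the constants and the functions with two zeros and $S(0)=-1$. In the latter case the symmetries force $\sinh\z$ to be purely imaginary at the zeros. We obtain the following.

\begin{theorem}
A scalar model is strictly local if and only if
\[
S=\pm1\qquad\text{or}\qquad S(\t)=\frac{\sinh\t-ig}{\sinh\t+ig}\quad\text{for some }g>0 .
\]
In all other scalar models, the algebras of sufficiently narrow double cones are trivial.
\end{theorem}

For $g\le1$ these are the sinh-Gordon S-matrices, at all couplings. For $g>1$ they are their continuations known as staircase models.

\subsubsection*{Twisted tensor products}

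Let $\varphi$ be an inner function on the upper half-plane, continuous on $\RR\setminus\{0\}$, with $\varphi(-p)=\overline{\varphi(p)}$. The tensor product of two scalar models $S_1,S_2$ twisted by $\varphi$ is the diagonal model with two neutral particles and
\[
S_{11}=S_1,\qquad S_{22}=S_2,\qquad S_{21}(\t)=\varphi(e^\t),\qquad S_{12}(\t)=\varphi(-e^{-\t}).
\]
For $S_1=S_2=1$ this is the triple $\widetilde\M_{\mathrm r,\varphi}$ of \cite[Section 6]{T}. Indeed, restricting wave functions to the strings in which the index $2$ comes first identifies $\H$ with a tensor product of two Fock spaces. The fields $J\phi(\xi)J$ then become the two families of generators used there.

The entry $Z_{12}$ is the degree of $\varphi$, understood to be infinite unless $\varphi$ is a finite Blaschke product. If $\varphi$ is nonconstant, (d) requires both diagonal entries of $2\e-Z$ to be positive. This forces $S_1=S_2=-1$.

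\begin{theorem}
For nonconstant $\varphi$, the twisted tensor product is strictly local if and only if $S_1=S_2=-1$ and $\varphi$ has degree one or two. Otherwise the algebras of sufficiently narrow double cones are trivial. In particular, for a nonconstant finite Blaschke product $\varphi$, the twisted product of two free fields has trivial algebras in narrow double cones and a cyclic vacuum for wide ones.
\end{theorem}

The bosonic Federbush models of \cite[Section 5]{T} have constant diagonal S-matrices, so $Z=0$. They therefore satisfy modular nuclearity at every real coupling. In \cite{T} this was obtained for the couplings coming from finite cyclic groups, and the wedge-split property for all couplings.

One can also couple any finite number of neutral Ising particles, $S_{aa}=-1$. Then $Z$ is the adjacency matrix of a multigraph, and (d) says that $\|Z\|\le2$. By Smith's classification \cite{Sm}, the model is strictly local exactly when every component of this multigraph is a finite or affine Dynkin diagram of type $A$, $D$ or $E$.

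\subsubsection*{The $\mathrm{O}(N)$ $\sigma$-models}

Let $N\ge3$, $\beta=1/(N-2)$ and $y=i\t/2\pi$. Let $P_{\rm s},P_{\rm a},P_0$ be the projections of $\CC^N\otimes\CC^N$ onto the traceless symmetric, antisymmetric and invariant tensors. The Zamolodchikov S-matrix \cite{ZZ}, which satisfies the axioms of Section \ref{prelim} \cite{LS,AL}, is
\begin{gather*}
S(\t)=\sigma(\t)\Big(P_{\rm s}-\frac{\t+2\pi i\beta}{\t-2\pi i\beta}\,P_{\rm a}+\frac{\t+2\pi i\beta}{\t-2\pi i\beta}\cdot\frac{\t+i\pi}{\t-i\pi}\,P_0\Big),\\
\sigma(\t)=-\frac{\Gamma(1+y)\,\Gamma(\frac12-y)\,\Gamma(\frac12+\beta+y)\,\Gamma(\beta-y)}{\Gamma(1-y)\,\Gamma(\frac12+y)\,\Gamma(\frac12+\beta-y)\,\Gamma(\beta+y)}.
\end{gather*}

\begin{theorem}\label{th:on}
For every $N\ge3$, the Borchers triple of this S-matrix satisfies modular nuclearity. It defines an asymptotically complete Haag-Kastler net with two-particle S-matrix $S$, in which the vacuum is cyclic for every double cone.
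\end{theorem}
\begin{proof}
We check (S). By Stirling's formula, $\sigma$ and $S$ are holomorphic and bounded on $|\im\z|<\kappa$ for $\kappa<\min(2\pi\beta,\pi/2)$. Clearly $S(0)=-1$. The coefficients of the three projections in the parentheses have modulus at least $1$ in the upper half-plane. Hence $\|S(\z)v\|\ge|\sigma(\z)|\,\|v\|$ for $0\le\im\z<\kappa$.

The integral representation of $\Gamma'/\Gamma$ gives the kernel familiar from \cite{HN},
\[
K(\t)=2\int_0^\infty\frac{e^{-2\pi\beta\nu}+e^{-\pi\nu}}{1+e^{-\pi\nu}}\cos(\nu\t)\,d\nu .
\]
Two integrations by parts show that $K(\t)=O(\t^{-2})$, so $K$ is integrable. Finally,
\[
1-\frac{\hat K(\nu)}{2\pi}=\frac{1-e^{-2\pi\beta|\nu|}}{1+e^{-\pi|\nu|}}\ge c\min(\nu^2,1).
\]
Theorem \ref{th:all} applies.
\end{proof}

\section{Summary and outlook}

For diagonal scattering without bound states, strict locality is decided by the inequality $Z\le2\e$. When it holds, the zeros of the wave functions outweigh the effect of the phase shifts, and modular nuclearity follows at all distances. When it fails, exponentially many clusters of particles exclude observables from small regions. The regular indecomposable models of the second kind thus have a genuine minimal length.

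Several questions remain. We have not computed this length, nor shown that the thresholds for nontriviality, cyclicity and nuclearity coincide. For non-diagonal S-matrices, condition (S) is only shown to be sufficient. For non-regular S-matrices we do not know whether wide double cones contain observables. Our arguments use the particle structure, so they do not cover the abstract wedge-split triples that are allowed as inputs for the constant twists in \cite{T}. Finally, the nets constructed here are specified by their S-matrices, and we have not identified them with Lagrangian or lattice constructions.

\end{document}
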